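# A sharp avalanche transition driven by a single ergodic inclusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how a localized spin chain responds to the insertion of one ergodic bubble. Numerics on the random field Heisenberg chain have suggested that the response of the on-site purities need not decay with distance, but could not exclude artefacts. We prove this effect, for arbitrarily long chains, in a periodically driven model of interacting spins with sparse couplings that decay on a length $\xi$. Without the bubble, the chain is localized for every $\xi$. For $\xi>\xi_*=1/\log 2$, a bubble of fixed size brings the purity of every site exponentially close to $1/2$, apart from an exceptional event of small probability. For $\xi\le\xi_*$, the far end of the chain stays pure. The threshold is exactly the one predicted by avalanche theory. In two or more dimensions, a finite bubble thermalizes the system for every $\xi>0$.

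## I. Introduction

Disorder can stop the motion of a quantum particle [1], and it has long been argued that this survives interactions [2]. The resulting many-body localized (MBL) phase is described by quasi-local conserved spins, or l-bits [3]. At strong disorder this picture is supported by a proof that assumes limited level attraction [4]. That proof was recently amended, extended to XXZ chains with bond disorder, and made unconditional for chains with weak links [5].

The main threat to MBL is the avalanche proposed by De Roeck and Huveneers [6,7]. A finite ergodic region absorbs nearby l-bits, becomes a better bath, and never stops growing if the localization length exceeds a critical value. The evidence comes from simulations of idealized models [8,9] and of chains coupled to Markovian baths [10]. Colmenarez, Luitz and De Roeck [11] inserted a random matrix bubble into the Heisenberg chain. For up to 20 sites and intermediate disorder, they found a small shift of the on-site purities that hardly decays with distance. They regarded this as a tentative confirmation, because finite size effects and the $U(1)$ symmetry might produce a similar signal.

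Less is known rigorously. De Roeck and Hannani [12] proved localization for the quantum sun model, a toy model of the avalanche, far below its conjectured threshold. They point out that the delocalized side is open. Von Soosten and Warzel [13] proved delocalization in part of the expected range for the related ultrametric ensemble [14]. The couplings there are dense random matrices, and no bubble is needed to start the process.

In this work we prove the effect sought in Ref. [11] in a driven chain. The same chain is localized without the bubble and thermal with it, the bubble does not grow with the system, and the threshold is sharp. We do not assume that absorbed spins behave as a random matrix. The proof shows that they are a good enough bath for the next spin.

## II. Model

We place $L$ spins on a ring and label them $1,\dots,L$ by increasing distance from a marked bond. Spin $n$ is then at distance $r_n=\lceil n/2\rceil$, and $\Lambda_n=\{1,\dots,n\}$ is an arc. The Pauli matrices are $X_i,Y_i,Z_i$, and a *configuration* is a vector of the $Z$ basis. One period of the evolution is

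$$
U=K_L\cdots K_1\,R\,e^{-iH_0},\qquad H_0=\sum_i h_iZ_i+H_{\rm int}. \tag{1}
$$

All random ingredients below are independent.

**The l-bits.** The fields $h_i$ are uniform in $[0,2\pi)$. The interaction $H_{\rm int}$ is any fixed sum of real functions of the $Z_i$ in which each spin shares terms with at most $k$ others. Its strength is arbitrary. The Ising part of the XXZ chain is an example.

**The couplings.** The gate $K_n$ acts on $\Lambda_n$. It is a product of a Poisson number, of mean $p_n2^n$, of independent two-level rotations

$$
e^{i\theta_nW},\qquad W=e^{i\varphi}|x\rangle\langle y|+e^{-i\varphi}|y\rangle\langle x|. \tag{2}
$$

Here $\varphi$ is a uniform phase and $(x,y)$ is a uniform pair of distinct configurations of $\Lambda_n$. These are steps of a Kac walk [15] with a small angle. Unless stated otherwise,

$$
\theta_n=e^{-r_n/\xi},\qquad p_n=p/n^2,\qquad 0<p\le1. \tag{3}
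$$

We write $\Gamma_n=p_n\theta_n^2$ for the golden rule rate of $K_n$.

For large $n$, with high probability no configuration is touched by more than $n$ rotations of $K_n$. Expanding the product then gives $\|K_n-1\|\le4n\theta_n$. Thus $\xi$ is the decay length of the couplings in operator norm, as in Ref. [11]. The sparse form is motivated by the numerical finding that distant l-bits relax through a few strong near-resonances [16].

**The bubble.** In the bubble-less chain, $R=1$. To insert a bubble, we take $R$ to be a Haar random unitary on $\Lambda_\ell$, of dimension $N=2^\ell$. Nothing else is changed.

**Observables.** Let $\psi_a$ be any orthonormal eigenbasis of $U$. For a product $A$ of Pauli matrices, which we call a Pauli string, set

$$
q(A)=2^{-L}\sum_a\langle\psi_a|A|\psi_a\rangle^2 .
$$

The purity $\mathrm{Tr}\rho_i^2$ of site $i$, averaged over the eigenstates, is

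$$
\bar\gamma_i=\tfrac12\big[1+q(X_i)+q(Y_i)+q(Z_i)\big]. \tag{4}
$$

It equals $1$ for a frozen spin and $1/2$ for a thermal one. The symbol $\mathbb E$ denotes the disorder average.

## III. Change of local thermality

**Theoretical background.** Suppose that the spins in $\Lambda_{n-1}$ form a bath, with level spacing of order $2^{-n}$. Avalanche theory says that spin $n$ is absorbed when $2^n\Gamma_n\gg1$. Up to powers of $n$, this product is $e^{n(1/\xi_*-1/\xi)}$ with $\xi_*=1/\log2$. For $\xi>\xi_*$, Ref. [11] therefore predicts two kinds of samples. In some the avalanche fails to start. In the others, $\bar\gamma_i-1/2$ is an inverse power of an effective dimension, which in our model is $d_{{\rm eff},i}=2^L\Gamma_i$.

**Large distance behaviour.** Our main result establishes this transition.

**Theorem 1.** *Consider the model (1)–(3). The constants $C$ and $\ell_0$ depend only on $\xi$, $p$ and $k$.*

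*(a) Without a bubble, for every $\xi$ and $L$, there is an event $\Omega^0$ of probability at least $1-27p$ such that*

$$
\mathbb E\big[1_{\Omega^0}(1-\bar\gamma_i)\big]\le 4p/i\qquad\text{for all }i .
$$

*(b) Let $\xi>\xi_*$ and $\nu=\min(1/\xi,\,1/\xi_*-1/\xi)$. With a bubble of any size $\ell\ge\ell_0$, and for every $L>\ell$, there is an event $\Omega$ of probability at least $1-2^{-\ell}$ such that*

$$
\mathbb E\big[1_\Omega(\bar\gamma_i-\tfrac12)\big]\le C\sqrt L\,e^{-\nu L/12}\qquad\text{for all }i .
$$

*The same bound holds for $\mathbb E[1_\Omega\,q(A)]$ for every Pauli string $A\ne1$.*

*(c) For every $\xi$, without a bubble or with a bubble of size $\ell<i$, we have $\mathbb E(1-\bar\gamma_i)\le C\,d_{{\rm eff},i}^{1/2}$. In particular, for $\xi\le\xi_*$,*

$$
\mathbb E(1-\bar\gamma_L)\le CL^{-1}e^{-L(1/\xi-1/\xi_*)/2}.
$$

Combining (a) and (b), the response to the bubble for $\xi>\xi_*$ satisfies

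$$
\mathbb E\,\bar\gamma_i^{\text{no bubble}}-\mathbb E\,\bar\gamma_i^{\text{bubble}}\ \ge\ \tfrac12-18p-2^{-\ell}-C\sqrt L\,e^{-\nu L/12} \tag{5}
$$

at every site. For small $p$ this is close to the largest possible value, however far the site is from the bubble. For $\xi\le\xi_*$, part (c) shows that the response at the farthest site vanishes as $L\to\infty$.

The graph of configurations joined by rotations does not depend on $\xi$, so the transition at $\xi_*$ is not a percolation transition. Part (b) also gives a volume law. The purity of a region $B$ is $2^{-|B|}\sum_A\langle A\rangle^2$, where $A$ runs over the Pauli strings on $B$. On $\Omega$, its mean is therefore at most $2^{-|B|}(1+o(1))$ whenever $|B|\le\nu L/20$.

**General criteria.** Parts (b) and (c) follow from two statements that hold in any geometry, for any angles $0<\theta_n\le1$ and any densities $p_n>0$. In particular, they do not require $p_n$ to be small.

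**Theorem 2.** *Let $L>\ell$, and suppose that $\kappa\Gamma_n\le\Gamma_{n+1}\le\Gamma_n\le1/4$ for $n>\ell$, with $0<\kappa\le1$. Put*

$$
\varepsilon_n=n\big[\theta_n+(2^n\Gamma_n)^{-1/2}\big],\qquad \bar\varepsilon=\sum_{\ell<n\le L}2^{-(L-n)/2}\varepsilon_n .
$$

*There are $c_0,C>0$, depending only on $\kappa$ and $k$, with the following property. If $\sum_{\ell<n\le L}\varepsilon_n\le c_0$, then the system with the bubble has an event $\Omega$ of probability at least $1-2^{-\ell}$ such that*

$$
\mathbb E[1_\Omega\,q(A)]\le C\bar\varepsilon^{\,1/6}\qquad\text{for every Pauli string }A\neq1 .
$$

*On $\Omega$, every eigenstate satisfies $|\langle u|\psi_a\rangle|^2\le\Gamma_L$ for every configuration $u$.*

**Theorem 3.** *If $R=1$ or $i>\ell$, then $\mathbb E(1-\bar\gamma_i)\le C\big(2^L\sum_{n\ge i}\Gamma_n\big)^{1/2}$, with an absolute constant $C$.*

For the choice (3) we may take $\kappa=e^{-2/\xi}/4$. If $\xi>\xi_*$, then $\varepsilon_n\le Cn^2e^{-\nu n/2}$. This is summable, so Theorem 2 applies for large $\ell$. Since $\nu\le\log2$, we have $\bar\varepsilon\le CL^3e^{-\nu L/2}$, which gives Theorem 1(b). Theorem 1(c) follows from $\sum_{n\ge i}\Gamma_n\le C\Gamma_i$. Theorem 2 is proved in SM Secs. A–C, Theorem 3 in SM Sec. D, and Theorem 1(a) in SM Sec. E.

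**Higher dimensions.** Take the $L$ sites of $\mathbb Z^d$ closest to the origin, with $d\ge2$, and let $r_n$ in (3) be the graph distance of the $n$th site. Then $r_n$ is of order $n^{1/d}$, so $\varepsilon_n\le Ce^{-cn^{1/d}}$ for every $\xi>0$. A finite bubble therefore thermalizes every site, with error $Ce^{-cL^{1/d}}$. The proof of Theorem 1(a) does not use the geometry, so the bubble-less system is still localized.

**Avalanches that halt.** Return to the ring with $\xi<\xi_*$, and now measure the decay from the edge of the bubble: $\theta_n=\ell^{-2}e^{-\lceil(n-\ell)/2\rceil/\xi}$ for $n>\ell$. Write $L=\ell+2r$ and

$$
r_c=\frac{\log N}{2(1/\xi-1/\xi_*)} .
$$

Fix $\delta>0$ and let $\ell\to\infty$.

- If $1\le r\le(1-\delta)r_c$, then $2^n\Gamma_n\ge cN^\delta\ell^{-6}$ for $\ell<n\le L$, and $\sum_{n>\ell} n\theta_n\le C/\ell$. Theorem 2 gives $\mathbb E\bar\gamma_i\to1/2$ for all $i$.
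- If $r\ge(1+\delta)r_c$, then $2^L\Gamma_L\le N^{-\delta}$. Theorem 3 gives $\mathbb E\bar\gamma_L\to1$.

The length $r_c$ is the one obtained heuristically in Refs. [6,11].

**Mechanism.** We follow the matrix elements of the resolvent as spins are added one at a time. If they are bounded at resolution $\Gamma_n$, then the inner region looks like a continuum to $K_n$. In that case $K_n$ acts as a golden rule broadening, up to an error $\varepsilon_n$. The broadening keeps the resolvent bounded at the finer resolution $\Gamma_{n+1}$, as the next spin requires. The bubble supplies the first step, and the errors are summable precisely when $\xi>\xi_*$.

We use the method of characteristics, which was applied scale by scale to Gaussian matrices in Ref. [13] and to unitary Brownian motion in Ref. [17]. Deriving eigenstate thermalization from a product of two resolvents follows Ref. [18]. The additional issue here is that a sparse gate broadens the levels only if the previous scale is already delocalized.

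## IV. Conclusion

We have proved that one finite ergodic inclusion can thermalize an arbitrarily long chain that is localized without it. The response of the purities is of order one at all distances when $\xi>1/\log2$, and it vanishes at the far end otherwise. The model has no $U(1)$ symmetry and the bounds hold for all $L$, so the artefacts discussed in Ref. [11] cannot account for the effect.

These results do not decide the fate of the static Heisenberg chain. Our system is driven, and its couplings are random many-spin gates centred on one bond. Its localization without the bubble relies on these gates being dilute. Below threshold we control the sites with $d_{{\rm eff},i}\ll1$, but not a fixed site as $L\to\infty$. The exponent $1/6$ is not expected to be optimal.

## Supplementary material

We write $\|f\|_\rho^2$ for the mean of $|f|^2$ on the circle $|z|=\rho$. The proofs use four standard results.

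- **Bernstein's inequality** [19]. Let a real martingale start at zero, with jumps at most $J$ in modulus and predictable quadratic variation at most $V$. Its supremum in modulus exceeds $s$ with probability at most $2\exp[-s^2/(2V+2Js)]$.
- **Littlewood's subordination theorem** [20]. Let $\omega$ be analytic from the unit disc into $\{|w|<\rho\}$, with $\omega(0)=0$. If $f$ is analytic near $\{|w|\le\rho\}$, then $\|f\circ\omega\|_{\rho'}\le\|f\|_\rho$ for all $\rho'<1$.
- **Concentration of Haar measure** [21]. A real function on $U(N)$ that is $1$-Lipschitz in Hilbert–Schmidt norm deviates from its mean by $s$ with probability at most $2e^{-cNs^2}$.
- **Rellich's theorem** [22]. A unitary matrix that is analytic in one real parameter has analytic eigenvalues and an analytic orthonormal eigenbasis.

### A. Action of a single gate

For a unitary $U$ in dimension $D=2^n$ and for $|z|<1$, define

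$$
G=(1-zU)^{-1},\qquad \hat G=G-1=zUG,\qquad F=2G-1,\qquad m=\tau(F),
$$

where $\tau=D^{-1}\mathrm{Tr}$. These operators are normal and commute, and

$$
G+G^\dagger-1=(1-|z|^2)\,GG^\dagger,\qquad z\,\partial_zG=G\hat G. \tag{6}
$$

We call $U$ *$(\eta,\delta)$-flat* if $|G_{uv}(z)-\delta_{uv}|\le\delta$ for all configurations $u,v$ and all $|z|\le e^{-\eta}$. Multiplying $U$ by a phase does not affect this property.

In this section $K$ is a product of a Poisson number, of mean $pD$, of rotations with angle $\theta\le1$. The density $p>0$ is arbitrary. We set $\Gamma=p\theta^2$ and $\varepsilon=n[\theta+(D\Gamma)^{-1/2}]$, and we write $G^0$ and $G^1$ for the resolvents of $U$ and $KU$.

**Proposition 4.** *For each $\beta\ge1$ there are $c,C>0$ with the following property. Let $\Gamma\le1/4$, let $U$ be a fixed $(\Gamma/2,1/8)$-flat unitary, and let $0<\lambda\le1$ satisfy $\lambda^{-5}\varepsilon\le c$. There is an analytic map $\omega$ from the unit disc into $\{|w|<e^{-\Gamma/2}\}$, with $\omega(0)=0$ and determined by $U$ and $\Gamma$, such that:*

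*(i) With probability at least $1-D^{-\beta}$, for all $u,v$ and all $|z|\le e^{-\lambda\Gamma}$,*

$$
|G^1_{uv}(z)-G^0_{uv}(\omega(z))|\le C\lambda^{-5}\varepsilon .
$$

*(ii) Let $A\ne1$ be a Pauli string and $f=\tau(A\hat G^0)$. The quantity $q(A)$, computed for $KU$, satisfies*

$$
\mathbb E\,q(A)\le C\big(\lambda+\lambda^{-5}\varepsilon+\|f\|^2_{e^{-\Gamma/2}}\big).
$$

*Proof.* Put $\eta=\lambda\Gamma$. For small $c$, the hypothesis implies that $D$ is large, that $\theta+1/D\le\varepsilon$, and that $\eta\ge D^{-2}$.

**Step 1: the characteristic.** On $|w|\le e^{-\Gamma/2}$ we have $|m^0(w)-1|\le1/4$. Hence $|ze^{-\Gamma m^0(w)}|<e^{-3\Gamma/4}$ there, for every $|z|<1$. By Rouché's theorem, the equation

$$
w=z\,e^{-\Gamma m^0(w)} \tag{7}
$$

has exactly one root $w=\omega(z)$ in that disc. The root is simple, so $\omega$ is analytic, and $\omega(0)=0$.

Fix $z$ with $|z|=e^{-\eta}$. Let $w=\omega(z)$, $\mu=m^0(w)$ and $z_t=we^{t\Gamma\mu}$ for $0\le t\le1$, so that $z_1=z$. Then

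$$
\eta_t:=-\log|z_t|=\eta+(1-t)\Gamma\,\mathrm{Re}\,\mu\le9/16 .
$$

In this range $1-|z_t|^2\ge\eta_t$ and $1-|z_t|\ge\eta_t/2$. From $3/4\le\mathrm{Re}\,\mu\le5/4$ we get

$$
\int_0^1\frac{\Gamma\,dt}{\eta_t}\le\frac43\log\frac3\lambda,\qquad \int_0^1\frac{\Gamma\,dt}{\eta_t^2}\le\frac4{3\eta}. \tag{8}
$$

Let rotations arrive at rate $pD$ and multiply $U$ from the left. This defines a process $U_t$ with $U_1=KU$. Set $G_t=(1-z_tU_t)^{-1}$ and $\Delta_t=\max_{u,v}|(G_t-G_0)_{uv}|$. Let $T$ be the first time at which

$$
\Delta_t\ge\Delta_*:=C_1\lambda^{-5}\varepsilon .
$$

We choose $C_1\ge1$ below, and then take $c$ so small that $\Delta_*\le1/8$. The constants in Steps 2 and 3 do not depend on $C_1$.

For $t<T$, all entries of $\hat G_t$ are at most $1/4$ in modulus. By (6),

$$
\text{each row and column of }G_t\text{ and }\hat G_t\text{ has squared norm at most }\frac3{2\eta_t}. \tag{9}
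$$

Also $\|G_t\|\le2/\eta_t$ at all times.

**Step 2: one rotation.** Let $P=W^2$ be the projector on the two rotated configurations. Put

$$
b=e^{i\theta W}-1=i\theta W-\tfrac12\theta^2P+O(\theta^3).
$$

Before time $T$ we have $\|P\hat GP\|\le1/2$. The resolvent identity then shows that a rotation changes $G$ by $GS\hat G$, where

$$
S=\sum_{j\ge0}b(\hat Gb)^j=i\theta W-\tfrac12\theta^2\,WFW+S',\qquad S'=PS'P,\quad\|S'\|\le C\theta^3. \tag{10}
$$

Let $[\,\cdot\,]$ denote the average over $x,y,\varphi$. Then $[W]=0$ and $[P]=2/D$. For any matrix $B$, the terms of $WBW$ containing $e^{\pm2i\varphi}$ average to zero, which leaves

$$
[WBW]=\frac2D\big(\tau(B)+E_B\big),\qquad E_B=\mathrm{diag}_x\frac{\tau(B)-B_{xx}}{D-1}. \tag{11}
$$

For unit vectors $u,v$ we have $|\langle u|S'|v\rangle|\le C\theta^3\|Pu\|\|Pv\|$. The Cauchy–Schwarz inequality gives $\|[S']\|\le C\theta^3/D$. Therefore $pD[S]=-\Gamma m_t+O(\Gamma\varepsilon)$ in operator norm.

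By (6), the motion of $z_t$ adds $\Gamma\mu\,G_t\hat G_t$ to the drift. Since $|m_t-\mu|\le2\Delta_t$, the total drift of $G_t$ is

$$
G_t\,\Xi_t\,\hat G_t,\qquad\|\Xi_t\|\le\Gamma(2\Delta_t+C\varepsilon). \tag{12}
$$

**Step 3: fluctuations.** Consider the martingale part of $(G_t)_{uv}$, stopped at $T$. Its jumps are at most $C\theta$, because the entries of $G$ are bounded. By (9),

$$
\big[\,|(GW\hat G)_{uv}|^2\big]=\big[\,|G_{ux}\hat G_{yv}|^2+|G_{uy}\hat G_{xv}|^2\big]\le\frac C{D^2\eta^2}.
$$

The remainder $S-i\theta W$ has norm $O(\theta^2)$ and is supported on the range of $P$. Its contribution to the mean square jump is at most

$$
C\theta^4\big[\,\|PG^\dagger u\|^2\,\|P\hat Gv\|^2\big]\le\frac{C\theta^4}{D\eta},
$$

where we bounded the first factor by a constant. Multiplying by the rate $pD$, the predictable quadratic variation is at most

$$
C\Big(\frac\Gamma{D\eta^2}+\frac{\Gamma\theta^2}\eta\Big)\le C\Big(\frac\varepsilon{n\lambda}\Big)^2 .
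$$

Apply Bernstein's inequality to the real and imaginary parts. For large $C_2$, all $D^2$ martingales stay below $C_2\varepsilon/\lambda$, except with probability $D^{-\beta-6}$. Outside that exceptional event, (9) and (12) give

$$
\Delta_t\le\frac{C_2\varepsilon}\lambda+\int_0^t\frac{\Gamma(3\Delta_s+C\varepsilon)}{\eta_s}\,ds\qquad(t\le T\wedge1).
$$

Gronwall's inequality and (8) yield $\Delta_t\le C(\varepsilon/\lambda)(3/\lambda)^4$. We choose $C_1$ so that this is at most $\Delta_*/2$. It follows that

$$
\mathbb P(T\le1)\le D^{-\beta-6}. \tag{13}
$$

The function $G^1_{uv}(z)-G^0_{uv}(\omega(z))$ is analytic in the unit disc and bounded by $C/(1-|z|)$. Its derivative on $|z|=e^{-\eta}$ is therefore at most $CD^4$. We apply (13) on a net of spacing $D^{-5}$ on this circle and use the maximum principle. This proves (i).

**Step 4: two resolvents.** Consider the real quantity $Q_t=\tau(G_tAG_t^\dagger A)$. Before time $T$, its drift is

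$$
2\,\mathrm{Re}\,\tau(G\Xi\hat GAG^\dagger A)+p\big[\mathrm{Tr}(SBS^\dagger B')\big],\qquad B=\hat GA\hat G^\dagger,\quad B'=G^\dagger AG .
$$

The first term is at most $2\|\Xi\|\,\|G\|\,\tau(GG^\dagger)\le C\Gamma\Delta_*/\eta_t^2$.

By (9), all entries of $B$ and $B'$ are $O(1/\eta_t)$. By (10) and (11), the second term is therefore

$$
2\Gamma\,\tau(B)\,\tau(B')+O(\Gamma\varepsilon/\eta_t^2).
$$

Since $\tau(A)=0$, the identity (6) gives

$$
\tau(B')=\frac{2\,\mathrm{Re}\,\tau(A\hat G_t)}{1-|z_t|^2},\qquad\tau(B)=|z_t|^2\,\tau(B').
$$

Each row of a Pauli string has a single nonzero entry, of modulus one. Hence $|\tau(A\hat G_t)-f(w)|\le\Delta_t$. Altogether, the drift of $Q_t$ is at most $C\Gamma(|f(w)|^2+\Delta_*)/\eta_t^2$.

Initially $Q_0\le3/(2\eta_0)\le2/\Gamma$. We integrate the drift up to $T\wedge1$ using (8). The event $T\le1$ is handled by (13) and the bound $|Q_t|\le4/\eta^2$. The result is

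$$
\eta\,\mathbb E\,Q_1\le2\lambda+C\big(|f(\omega(z))|^2+\Delta_*\big). \tag{14}
$$

Finally, let $e^{iE_a}$ be the eigenvalues of $KU$. Averaging $Q_1$ over the argument of $z$ gives

$$
\frac1D\sum_{a,b}\mathrm{Re}\,\frac{|\langle\psi_a|A|\psi_b\rangle|^2}{1-e^{-2\eta}e^{i(E_a-E_b)}}\ \ge\ \frac{q(A)}{2\eta},
$$

because every term is nonnegative. We average (14) over the same circle and apply Littlewood's theorem to $f\circ\omega$. This proves (ii). ∎

### B. The bubble as a seed

We need a local law for a Haar unitary. It can be obtained from Proposition 4 itself.

**Lemma 5.** *For each $\beta\ge1$ there are $c,C>0$ with the following property. Let $N=2^\ell$, $\eta\le1/8$ and $\delta=\ell(N\eta)^{-1/2}\le c$. A Haar unitary of dimension $N$ is $(\eta,C\delta)$-flat with probability at least $1-N^{-\beta}$.*

*Proof.* For small $c$, the hypothesis forces $\ell$ to be large. Invariance under a global phase gives $\mathbb EG_{uv}=\delta_{uv}$. On $|z|=e^{-1/8}$, the entry $G_{uv}$ is a Lipschitz function of the unitary and of $z$, with absolute constants. We use concentration on a net of $N$ points, and then the maximum principle. The unitary is thus $(1/8,\,C\ell N^{-1/2})$-flat, except with probability $CN^3e^{-c'\ell^2}$.

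Let $\eta^{(j)}=2^{-j}/8$. Multiply the unitary by an independent gate with $\theta=1/N$ and $\Gamma=2\eta^{(j)}$. The product is again Haar distributed. Proposition 4(i), with $\lambda=1/4$ and exponent $\beta+1$, turns flatness at resolution $\eta^{(j)}$ into flatness at resolution $\eta^{(j+1)}$. The error grows by at most $C\ell(N\eta^{(j)})^{-1/2}$, and the failure probability grows by at most $N^{-\beta-1}$.

We stop when $\eta^{(j)}\le\eta$, which takes at most $\ell$ steps. The errors form a geometric sum bounded by $C\delta$. In particular they stay below $1/8$, as each application of Proposition 4 requires. ∎

### C. Propagation of the avalanche

We now prove Theorem 2. Set $\Gamma_{L+1}=\Gamma_L$ and $\rho_n=e^{-\Gamma_{n+1}/2}$. For $n\ge\ell$ and a configuration $\sigma$ of the spins outside $\Lambda_n$, define the following unitary on $\Lambda_n$:

$$
U_n^\sigma=K_n\cdots K_1R\,\exp\Big(-i\sum_{j\le n}h_jZ_j-iH_{\rm int}(\,\cdot\,,\sigma)\Big).
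$$

Then $U_L=U$, and

$$
U_n^\sigma=K_nV_n^\sigma,\qquad V_n^\sigma=e^{-ih_n}U_{n-1}^{+\sigma}\oplus e^{ih_n}U_{n-1}^{-\sigma}, \tag{15}
$$

where $\pm$ is the value of spin $n$.

Up to an overall phase, $U_n^\sigma$ and $V_n^\sigma$ depend on at most $kn$ spins of $\sigma$. Such a phase only rotates $z$ and $\omega$ in (7), so it does not change the event in Proposition 4(i). A union bound over $\sigma$ therefore involves at most $2^{kn}$ events. We take $\beta=k+2$ throughout.

**Flatness at all scales.** Each $U_\ell^\sigma$ is Haar distributed. Apply Lemma 5 with $\eta=\Gamma_{\ell+1}/2$. Outside an event of probability $4^{-\ell}$, all the $U_\ell^\sigma$ are $(\Gamma_{\ell+1}/2,\,C\varepsilon_{\ell+1})$-flat. Call the good event $\Omega_\ell$.

Suppose that on $\Omega_{n-1}$ all the $U_{n-1}^\sigma$ are $(\Gamma_n/2,\delta_{n-1})$-flat, with $\delta_{n-1}\le1/8$. By (15), the same holds for $V_n^\sigma$, whatever the value of $h_n$. The gate $K_n$ is independent of $V_n^\sigma$, so Proposition 4 applies with $\lambda=\kappa/2$.

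Let $\Omega_n\subset\Omega_{n-1}$ be the event that conclusion (i) holds for all $\sigma$. Then $\mathbb P(\Omega_{n-1}\setminus\Omega_n)\le4^{-n}$. Since $\lambda\Gamma_n\le\Gamma_{n+1}/2$, on $\Omega_n$ all the $U_n^\sigma$ are $(\Gamma_{n+1}/2,\delta_n)$-flat, with

$$
\delta_n=\delta_{n-1}+C\varepsilon_n .
$$

For small $c_0$, every $\delta_n$ is at most $1/8$, and the induction continues up to $n=L$. We set $\Omega=\Omega_L$. Its complement has probability at most $\sum_{n\ge\ell}4^{-n}\le2^{-\ell}$.

To bound the eigenstates, let $\eta=\Gamma_L/2$ and $z=e^{-\eta-iE_a}$. On $\Omega$,

$$
\frac54\ge\mathrm{Re}\,F_{uu}(z)\ge\frac{|\langle u|\psi_a\rangle|^2}{\eta},
$$

which gives $|\langle u|\psi_a\rangle|^2\le\Gamma_L$.

**Averaging over the fields.** For a Pauli string $A$ on $\Lambda_n$, with the identity allowed, let $f^\sigma_{n,A}=\tau(A\hat G)$ be computed for $U_n^\sigma$. Define

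$$
\Phi_n=\max_{\sigma,A}\mathbb E\big[1_{\Omega_n}\|f^\sigma_{n,A}\|^2_{\rho_n}\big].
$$

Flatness gives $\Phi_\ell^{1/2}\le C\varepsilon_{\ell+1}$.

Write $A=A'\otimes s$, where $s$ acts on spin $n$ and has diagonal entries $s_\pm$. The corresponding trace for $V_n^\sigma$ is

$$
f(w)=\tfrac12\Big(s_+\,f^{+\sigma}_{n-1,A'}(e^{-ih_n}w)+s_-\,f^{-\sigma}_{n-1,A'}(e^{ih_n}w)\Big).
$$

Both functions on the right vanish at $w=0$. In $\|f\|^2_{\rho_{n-1}}$, the cross terms therefore carry factors $e^{\pm2ijh_n}$ with $j\ge1$. The field $h_n$ is independent of these two functions and of $\Omega_{n-1}$, so the cross terms average to zero. Hence

$$
\mathbb E\big[1_{\Omega_{n-1}}\|f\|^2_{\rho_{n-1}}\big]\le\tfrac12\Phi_{n-1}. \tag{16}
$$

On $\Omega_n$ we have $|f^\sigma_{n,A}-f\circ\omega|\le C\varepsilon_n$ for $|z|\le\rho_n$. Littlewood's theorem and the triangle inequality give

$$
\Phi_n^{1/2}\le2^{-1/2}\,\Phi_{n-1}^{1/2}+C\varepsilon_n .
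$$

Iterating this inequality yields $\Phi_{L-1}^{1/2}\le C\bar\varepsilon$.

**The last gate.** Apply Proposition 4(ii) to $K_L$, conditionally on $V_L$ and on the event $\Omega_{L-1}$. We take $\lambda=\varepsilon_L^{1/6}$, which is allowed for small $c_0$. Together with (16), this gives

$$
\mathbb E[1_\Omega\,q(A)]\le C\big(\varepsilon_L^{1/6}+\Phi_{L-1}\big)\le C\bar\varepsilon^{\,1/6}.
$$

This proves Theorem 2. ∎

### D. Frozen spins

The next lemma controls the eigenstates without any assumption on level spacings. Its proof uses the scattering matrix and time delay of one spin sector coupled to the other.

**Lemma 6.** *Let $V$ be a unitary in dimension $D$, with blocks $V_{\pm\pm}$ relative to a Pauli matrix $Z$. Let $U(h)=Ve^{-ihZ}$. For all but finitely many $h\in[0,2\pi)$, the value $q(Z)$ does not depend on the choice of eigenbasis. Moreover,*

$$
\frac1{2\pi}\int_0^{2\pi}\big(1-q(Z)\big)\,dh\le C\|V_{+-}\|_{\rm HS}.
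$$

*Proof.* Choose analytic eigenvalues $e^{iE_a(h)}$ and orthonormal eigenvectors $\psi_a(h)$. Differentiating the eigenvalue equation gives

$$
\langle\psi_b|Z|\psi_a\rangle=-E_a'\,\delta_{ab}\qquad\text{whenever }e^{iE_a}=e^{iE_b}.
$$

Two branches either coincide or meet at finitely many $h$. Outside a finite exceptional set, the compression of $Z$ to each eigenspace is therefore a scalar. This proves the first claim.

Let $\alpha_a=E_a+h$, and let $\psi_{a,\pm}$ be the two components of $\psi_a$. Then

$$
\alpha_a'=2\|\psi_{a,-}\|^2\ge0,\qquad 1-\langle\psi_a|Z|\psi_a\rangle^2=2\|\psi_{a,+}\|^2\alpha_a' .
$$

Changing variables from $h$ to $\alpha_a$ on each branch, we obtain

$$
D\int_0^{2\pi}\big(1-q(Z)\big)\,dh=2\int_0^{2\pi}d\alpha\sum_{(a,h):\ \alpha_a(h)\equiv\alpha}\|\psi_{a,+}(h)\|^2, \tag{17}
$$

where $\equiv$ means equality modulo $2\pi$. We discard the finitely many $\alpha$ that arise from a constant branch, from an exceptional $h$, or from an eigenvalue $e^{i\alpha}$ of $V_{++}$.

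For a term in the sum, put $\phi=e^{-ihZ}\psi_a$. Then $V\phi=(e^{i\alpha}\phi_+,\,e^{i(\alpha-2h)}\phi_-)$. It follows that

$$
\phi_+=B\phi_-,\qquad B=(e^{i\alpha}-V_{++})^{-1}V_{+-},
$$

and that $\phi_-\neq0$ is an eigenvector of $V_{--}+V_{-+}B$ with eigenvalue $e^{i(\alpha-2h)}$. This last matrix is unitary, because $V$ preserves the norm of $(B\chi,\chi)$ for every vector $\chi$.

The vectors $\phi_-$ with $h\in[0,\pi)$ are mutually orthogonal. For different $h$ their eigenvalues differ, and for equal $h$ the compression of $Z$ is a scalar. The same holds for $h\in[\pi,2\pi)$. The sum in (17) is therefore at most $2\min(D,\|B\|_{\rm HS}^2)$.

Let $\mu_j$ be the eigenvalues of $V_{++}$. Using $V_{+-}V_{+-}^\dagger=1-V_{++}V_{++}^\dagger$, we find

$$
\|B\|^2_{\rm HS}=\mathrm{Re}\,\mathrm{Tr}\,\frac{e^{i\alpha}+V_{++}}{e^{i\alpha}-V_{++}}=\sum_j\frac{1-|\mu_j|^2}{|e^{i\alpha}-\mu_j|^2}.
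$$

The function $\min(D,\cdot)$ is subadditive. Also, $|e^{i\alpha}-\mu_j|$ is at least a constant times the angle between $e^{i\alpha}$ and $\mu_j$. Hence (17) is at most

$$
C\sum_j\sqrt{D(1-|\mu_j|^2)}\le CD\Big(\sum_j(1-|\mu_j|^2)\Big)^{1/2}.
$$

We may assume $\|V_{+-}\|_{\rm HS}\le1/2$, since the lemma is trivial otherwise. Then

$$
\sum_j(1-|\mu_j|^2)\le-\log|\det V_{++}|^2=-\log\det(1-V_{+-}V_{+-}^\dagger)\le2\|V_{+-}\|_{\rm HS}^2 ,
$$

which completes the proof. ∎

To prove Theorem 3, write $U=Ve^{-ih_iZ_i}$, with $V$ independent of $h_i$. All factors of $V$ other than $\mathcal K=K_L\cdots K_i$ commute with $Z_i$. Therefore $\|V_{+-}\|_{\rm HS}\le\|\mathcal K-1\|_{\rm HS}$.

One rotation in $K_n$ has mean $1-2^{1-n}(1-\cos\theta_n)$. The mean of $K_n$ is thus the scalar $e^{-2p_n(1-\cos\theta_n)}\ge e^{-\Gamma_n}$. By independence,

$$
\mathbb E\|\mathcal K-1\|^2_{\rm HS}=2^{L+1}\big(1-\mathrm{Re}\,\mathbb E\,\tau(\mathcal K)\big)\le2^{L+1}\sum_{n\ge i}\Gamma_n .
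$$

By (4), $1-\bar\gamma_i\le\frac12(1-q(Z_i))$. Lemma 6 and the Cauchy–Schwarz inequality now give Theorem 3. ∎

### E. The chain without the bubble

Let $R=1$. For each rotation $(x,y)$ in $K_n$, join the configurations $(x,\sigma)$ and $(y,\sigma)$ for every $\sigma$ outside $\Lambda_n$. The operator $U$ is block diagonal over the connected clusters of this graph. We control the clusters with a differential inequality for their mean size, as is standard in percolation [23].

Reveal the gates in the order $n=1,2,\dots$, each as a Poisson process of rate $p_n2^n$ during one unit of time. While $K_n$ is being revealed, every cluster is a copy of a cluster of configurations of $\Lambda_n$. Let $\mathcal C_x$ be the cluster of $x$, and let $\chi$ be the average of $|\mathcal C_x|$ over $x$. Initially $\chi=1$, and $\chi$ never decreases.

A new rotation increases $\chi$ by at most $2^{1-n}|\mathcal C_x||\mathcal C_y|$. The mean of this increment over distinct $x,y$ is at most $2^{2-n}\chi^2$. As long as $\chi<2$, the drift of $\chi$ is therefore at most $16p_n$. Stop the process when $\chi\ge2$, and let $\Omega^0$ be the event that this never happens. Markov's inequality, applied to the stopped value of $\chi-1$, gives

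$$
1-\mathbb P(\Omega^0)\le16\sum_np_n\le27p .
$$

Call a cluster marked if it contains a rotation from a gate $K_n$ with $n\ge i$. Let $\phi_i$ be the fraction of configurations that lie in marked clusters. Such a rotation increases $\phi_i$ by at most $2^{-n}(|\mathcal C_x|+|\mathcal C_y|)$, which has mean $2^{1-n}\chi$. Before stopping, the drift of $\phi_i$ is thus at most $4p_n$, and

$$
\mathbb E[1_{\Omega^0}\phi_i]\le4\sum_{n\ge i}p_n\le8p/i .
$$

On an unmarked cluster, $Z_i$ is constant. In an eigenbasis adapted to the clusters, we therefore have $1-q(Z_i)\le\phi_i$. By Lemma 6, almost surely the same bound holds in every eigenbasis. Hence $1-\bar\gamma_i\le\phi_i/2$, which proves Theorem 1(a). ∎
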